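\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\Iso}{\operatorname{Iso}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\tM}{\widetilde M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\title{Closed Finsler manifolds with noncompact projective group\\ are projectively Riemannian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that a closed Finsler manifold whose group of projective transformations is noncompact has the geodesics of a Riemannian metric. The group may be discrete. Consequently, unless the manifold is projectively a spherical space form, the whole projective group acts by affine transformations of a projectively equivalent metric. For complete manifolds this conclusion is false.
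\end{abstract}

\section{Definitions and results}

All manifolds are connected and have dimension $n\ge2$. A \emph{Finsler metric} is a function $F:TM\to\R_{\ge0}$ such that
\begin{enumerate}
\item $F$ is smooth and positive off the zero section, and $F(t\xi)=tF(\xi)$ for $t\ge0$;
\item for $0\ne\xi\in T_xM$ the Hessian $h_\xi$ of $F|_{T_xM}$ at $\xi$ is positive definite on $T_xM/\R\xi$.
\end{enumerate}
Reversibility is not assumed. Two metrics are \emph{projectively equivalent} if they have the same geodesics, regarded as oriented unparametrized curves. The diffeomorphisms that preserve this family of curves form the \emph{projective group} $\Proj(M,F)$, which carries the $C^\infty$ topology. Those that also preserve the parametrized geodesics form the \emph{affine group} $\Aff(M,F)$.

There are two classical sources of noncompact projective groups on closed manifolds.

\begin{example}[Round sphere]\label{ex:sphere}
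The group $SL_{n+1}(\R)$ acts on $S^n$ and takes great circles to great circles.
\end{example}

\begin{example}[Flat factor]\label{ex:torus}
Let $N$ be a closed Riemannian manifold and $T^d$ a flat torus, $d\ge2$. Then $SL_d(\mathbb Z)$ acts affinely on $T^d\times N$. Here the identity component of the projective group is compact, so projective vector fields do not detect the noncompactness.
\end{example}

In both examples the same curves are the geodesics of many non-Riemannian metrics. On the sphere these are the solutions of Hilbert's fourth problem \cite{Po,AF}, which depend on an arbitrary function. One can therefore hope to determine the geodesics, but not the metric. Our main result does this.

\begin{theorem}\label{thm:main}
Let $(M,F)$ be a closed Finsler manifold. If $\Proj(M,F)$ is not compact, then $F$ is projectively equivalent to a Riemannian metric.
\end{theorem}

Together with the Riemannian theory, this shows that the two examples are the only phenomena.

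\begin{theorem}\label{thm:class}
Every closed Finsler manifold $(M,F)$ has at least one of the following properties.
\begin{enumerate}
\item $\Proj(M,F)$ is compact, and it is the isometry group of a Finsler metric projectively equivalent to $F$.
\item $F$ is projectively equivalent to a Riemannian metric of constant curvature $1$.
\item $F$ is projectively equivalent to a Riemannian metric $g$ with $\Proj(M,F)=\Aff(M,g)$, and the universal cover of $(M,g)$ splits off a Euclidean factor of dimension at least $2$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Suppose $(M,F)$ is closed and is not projectively equivalent to a spherical space form. Then $\Proj(M,F)$ is the affine group of a projectively equivalent metric, and its identity component consists of isometries of that metric. If $\pi_1(M)$ is finite, then $\Proj(M,F)$ is compact.
\end{corollary}

For Riemannian metrics and connected groups this is the \emph{projective Lichnerowicz--Obata conjecture}, proved by Matveev \cite{Ma07}. Zeghib \cite{Ze16} treated the full group of a closed Riemannian manifold; see also \cite{Ma18}. Matveev, Rademacher, Troyanov and Zeghib proved the conformal conjecture for Finsler metrics in \cite{MRTZ}, and ended their paper by proposing the projective one. The case of Randers metrics was settled in \cite{Ma12}. Rigidity theorems for projectively equivalent Finsler metrics on particular closed manifolds can be found in \cite{AB,La}.

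Matveev's theorem also holds for complete Riemannian manifolds. Its Finsler counterpart does not.

\begin{proposition}\label{prop:complete}
For every $n\ge3$ there is a complete reversible Finsler metric on $\R^n$ with a connected group of projective transformations that is not affine for any projectively equivalent Finsler metric.
\end{proposition}

In \cite{MRTZ} the conformal problem is reduced to the Riemannian one by averaging the norm in each tangent space. Such an average does not in general have the same geodesics. The proofs in \cite{Ma07,Ze16} use the action of the group on the finite-dimensional space of projectively equivalent Riemannian metrics, and the corresponding Finsler space can be infinite-dimensional. We obtain the Riemannian metric from a divergent sequence of transformations, in three stages.
\begin{itemize}
\item The sequence forces the geodesics to be those of a linear connection $\nabla$ (Section~\ref{sec:div}). The Fourier transform of $F$ then obeys a transport equation (Section~\ref{sec:crofton}).
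\item The most strongly contracted directions of the sequence are spanned by bounded vector fields $v$ on the universal cover with $\nabla v=\rho\cdot\id$ (Section~\ref{sec:conc}).
\item If none of these fields has a zero, the Taylor coefficients of the Fourier transform along $v^\perp$ yield a Riemannian metric. Otherwise the manifold is projectively a spherical space form (Section~\ref{sec:proof}).
\end{itemize}

\begin{remark}
Several ingredients have a history. Using first integrals to compare eigenvalues at distant points is a technique from \cite{Ma07}. The contracted directions are analogous to the approximately stable subspaces of \cite{Ze99}. The Fourier (or cosine) transform is the standard tool in Hilbert's fourth problem \cite{Po,AF}. The description of a field $v$ with a zero follows the Riemannian pattern of \cite{Ta}. The proof of Theorem~\ref{thm:main} does not use the Riemannian form of the conjecture.
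\end{remark}

\section{Divergent sequences}\label{sec:div}

From now on $M$ is closed. We fix an auxiliary Riemannian metric, with norm $|\cdot|$ and volume density $\mu$. The symbol $\xi^\perp$ denotes the annihilator of $\xi$ in the cotangent space. For $f\in\Proj(M,F)$ define $\varphi_f>0$ by $f^*\mu=\varphi_f^{\,n+1}\mu$, and put
\[
A_f\xi=\varphi_f^{-2}\,df(\xi),\qquad B_f\,p=\varphi_f\cdot p\circ(df)^{-1}\qquad(\xi\in TM,\ p\in T^*M).
\]
Then $A_{f^{-1}}=A_f^{-1}$, $B_{f^{-1}}=B_f^{-1}$, $|\det A_f|=\varphi_f^{1-n}$ and $|\det B_f|=\varphi_f^{-1}$. Let $\lambda_f(x)$ be the smallest singular value of $df_x$. The letters $c,C$ in estimates denote positive constants independent of $f$.

\begin{lemma}\label{lem:integral}
If $\xi,\xi'$ are unit tangent vectors of one oriented geodesic, then $|A_f\xi|\le C|A_f\xi'|$.
\end{lemma}

\begin{proof}
Let $\bar F=f^*F$, with Hessian $\bar h$. On the bundle of directions, the differentials of the Hilbert forms $F_{\xi^i}dx^i$ and $\bar F_{\xi^i}dx^i$ are closed $2$-forms whose common kernel is the geodesic line field. The ratio of their $(n-1)$st powers is therefore constant along geodesics. This ratio is the determinant of $\bar h_\xi$ with respect to $h_\xi$ on $T_xM/\R\xi$; it is the Painlev\'e integral, cf.\ \cite{Bu}.

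By homogeneity and compactness, $h_\eta(X,X)$ is comparable to $|X \bmod \eta|^2/|\eta|$. For unit $\xi$ the determinant is thus comparable to $\varphi_f^{2(n+1)}|df(\xi)|^{-n-1}=|A_f\xi|^{-n-1}$.
\end{proof}

\begin{lemma}\label{lem:div}
If $\Proj(M,F)$ is not compact, it contains a sequence $f_k$ such that
\begin{equation}\label{eq:div}
\lambda_{f_k}\to0\quad\text{and}\quad\lambda_{f_k^{-1}}\to0\qquad\text{almost everywhere.}
\end{equation}
\end{lemma}

\begin{proof}
Take a sequence $f_k$ without convergent subsequence. The inverses have the same property, so it suffices to show that $\lambda_{f_k}\to0$ in measure. Suppose that, along a subsequence, $\lambda_{f_k}\ge c$ on sets of measure at least $c$. Since $\int\varphi_{f_k}^{n+1}\mu=\mu(M)$, the maps $df_k^{\pm1}$ are uniformly bounded on sets $S_k$ whose measures are bounded below. The measures of $f_k(S_k)$ are then bounded below too.

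Let $a_k$ be the maximum of $\|A_{f_k}\|$, attained at $z_k$. We have $|A_{f_k}\xi|\ge\delta a_k$ for all unit $\xi\in T_{z_k}M$ outside the $\delta$-neighbourhood of a hyperplane. The minimizing geodesics from $z_k$ with directions in that neighbourhood cover a set of measure at most $C\delta$. Outside this set $\|A_{f_k}\|\ge\delta a_k/C$, by Lemma~\ref{lem:integral}. For a fixed small $\delta$ this applies at a point of $S_k$, so $a_k$ is bounded. The same holds for the inverses. Hence $A_{f_k}^{\pm1}$, $\varphi_{f_k}^{\pm1}$ and $df_k^{\pm1}$ are uniformly bounded on $M$, and we may assume that $f_k$ converges uniformly.

Given $x$, choose nearby points $z_1,z_2$ such that the short geodesics from them arrive at $x$ with independent velocities. Let $\Theta_{z_1,z_2}(x')$ be the pair of initial directions of the short geodesics from $z_1,z_2$ to $x'$. This map is an immersion near $x$, and
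\[
\Theta_{f_kz_1,f_kz_2}\circ f_k=\bigl(df_k(z_1)\times df_k(z_2)\bigr)\circ\Theta_{z_1,z_2}.
\]
Along a subsequence the right side converges smoothly, and $\Theta_{f_kz_1,f_kz_2}$ converges smoothly to an immersion near $\lim f_k(x)$. So a subsequence of $f_k$ converges in $C^\infty$. Its limit is a projective diffeomorphism, a contradiction.
\end{proof}

Until the end of Section~\ref{sec:proof} we fix a sequence satisfying \eqref{eq:div}.

\begin{lemma}\label{lem:douglas}
The geodesics of $F$ are the unparametrized geodesics of a torsion-free linear connection.
\end{lemma}

\begin{proof}
Write the geodesic equation in a chart as $\ddot x+2G(x,\dot x)=0$. The \emph{Douglas tensor} is the third $\xi$-derivative $D_x(\xi)$ of $G-\frac1{n+1}(\partial G^i/\partial\xi^i)\,\xi$. It is a projectively invariant tensor, homogeneous of degree $-1$ in $\xi$, and the lemma is equivalent to $D=0$; see \cite{Do,Sh}.

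Let $x$ be a point with $\lambda_k=\lambda_{f_k}(x)\to0$. Put $L_k=df_k(x)$ and choose unit vectors $e_k$ with $|L_ke_k|=\lambda_k$. Invariance means $D_x(\xi)=L_k^{-1}D_{f_kx}(L_k\xi)(L_k\cdot,L_k\cdot,L_k\cdot)$. Differentiating twice in the direction $e_k$ gives
\[
|\partial^2_{e_k}D_x(\xi)|\le C\,\lambda_k^{-1}\,\lambda_k^2\,|L_k\xi|^{-3}\,\|L_k\|^3 .
\]
Along a subsequence $e_k\to e$ and $L_k/\|L_k\|\to L\ne0$. Thus $\partial_e^2D_x=0$ off $\ker L$, and by continuity at all $\xi\neq0$. For $\xi\notin\R e$ the function $t\mapsto D_x(\xi+te)$ is affine and tends to zero at infinity, so it vanishes. Hence $D_x=0$ for almost every $x$, and so for every $x$.
\end{proof}

Among these connections exactly one preserves $\mu$. We call it $\nabla$, and its curvature $R$. Geodesics are henceforth parametrized affinely for $\nabla$. The reverse of a geodesic is now a geodesic, so $F(\xi)+F(-\xi)$ is projectively equivalent to $F$. We may and do assume that $F$ is reversible.

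\section{Strips and the Crofton function}\label{sec:crofton}

A \emph{strip} is a curve $\gamma(t)$ together with a parallel covector $p(t)$ along it such that $p(\dot\gamma)=0$. It is \emph{geodesic} if $\gamma$ is a geodesic.

The torsion-free connections with the same unparametrized geodesics as $\nabla$ are given by $1$-forms $\Upsilon$. We attach two connections to $\Upsilon$:
\begin{equation}\label{eq:change}
\nabla'_XY=\nabla_XY+\Upsilon(X)Y+\Upsilon(Y)X,\qquad \hat\nabla_XY=\nabla_XY+\Upsilon(Y)X.
\end{equation}
Their curvatures satisfy $\hat R(X,Y)=R'(X,Y)-\frac1{n+1}\tr R'(X,Y)\cdot\id$. On covectors $\hat\nabla_Xp=\nabla_Xp-p(X)\Upsilon$, so $\hat\nabla$ has the same strips as $\nabla$. The endomorphism $\hat R(X,Y)-R(X,Y)$ takes values in the span of $X$ and $Y$.

For a projective transformation $f$, the pullback $f^*\nabla$ is $\nabla'$ with $\Upsilon=d\log\varphi_f$. It follows that
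\begin{equation}\label{eq:AB}
\text{if $(\dot\gamma,p)$ is a geodesic strip, then so is $(A_f\dot\gamma,B_fp)$, after a change of time.}
\end{equation}

The \emph{Jacobi operator} $R_\xi$ is the endomorphism $X\mapsto R(X,\xi)\xi$ of $T_xM/\R\xi$. Passing from $\nabla$ to $\nabla'$ adds a scalar to it. Therefore the quartic form
\[
Q(\xi)=\tr R_\xi^2-\tfrac1{n-1}(\tr R_\xi)^2
\]
is invariant under projective transformations.

\begin{lemma}\label{lem:bounded}
There are positive definite quadratic forms $\theta_\xi$ on $\xi^\perp$, depending smoothly on the line $\R\xi$, with the following properties.
\begin{enumerate}
\item[(a)] Along a geodesic strip, $\theta_{\dot\gamma}(p)$ is constant. Each of $|\dot\gamma|$, $|p|$, $|A_f\dot\gamma|$, $|B_fp|$ varies at most by a factor $C$, independently of the length of the strip.
\item[(b)] The transpose $R_\xi^T$ is self-adjoint for $\theta_\xi$. In particular $R_\xi$ is diagonalizable over $\R$, and it is scalar if $Q(\xi)=0$. Moreover $|B_fR_\xi^Tp|\le C|\xi|^2|B_fp|$ for $p\in\xi^\perp$.
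\end{enumerate}
\end{lemma}

\begin{proof}
Denote the horizontal and vertical derivatives on $TM$ by $\nabla_i$ and $\partial_i$. The Euler--Lagrange equation says $\xi^l\nabla_l\partial_iF=\nabla_iF$. Apply $\partial_j$ and separate the skew and symmetric parts. We obtain the classical relations of Rapcs\'ak and Helmholtz (cf.\ \cite{CMS})
\begin{equation}\label{eq:rap}
\nabla_i\partial_jF=\nabla_j\partial_iF,\qquad \xi^l\nabla_lh=0 .
\end{equation}
So $h_{\dot\gamma}$ is parallel along a geodesic. Let $I(\xi)^{-n-1}$ be the determinant of $h_\xi$ with respect to the density $\iota_\xi\mu$ on $T_xM/\R\xi$. Then $I$ is positive, even, homogeneous of degree $1$, and constant along geodesics. Let $\theta_\xi$ be the dual form of $h_\xi$, divided by $I(\xi)$. Compactness and \eqref{eq:AB} give (a).

By \eqref{eq:rap} the cyclic sum of $[\nabla_i,\nabla_j]\partial_lF$ vanishes. With the Bianchi identity this says that the cyclic sum of $h_\xi(R(X,Y)\xi,Z)$ vanishes. For $Y=\xi$ we get the self-adjointness. Since $df$ conjugates $R_\xi$ to $R_{df(\xi)}$ up to an additive scalar, $R_\xi^T$ is also self-adjoint for the form $p\mapsto\theta_{df(\xi)}(B_fp)$. Its norm with respect to that form is its spectral radius, which does not depend on $f$.
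\end{proof}

The Fourier transform of $F|_{T_xM}$ with respect to $\mu$ is smooth off the origin, real, even, and homogeneous of degree $-n-1$. It depends smoothly on $x$. A constant multiple $m$ of it satisfies
\[
F(\xi)=\tfrac12\int_{|p|=1}|p(\xi)|\,m(p)\,dp,\qquad h_\xi(X,X)=\int_{|p|=1,\ p(\xi)=0}p(X)^2\,m(p)\,dp\quad(|\xi|=1);
\]
see \cite[Ch.~3]{Ko}. We call $m$ the \emph{Crofton function}. It need not be positive. We shall use that it tends to zero at infinity and that, by the second formula, \emph{it does not vanish identically on any hyperplane $\xi^\perp$}. Note that a group of linear maps preserving a nonzero continuous function of negative homogeneity is bounded, since an open set of vectors has bounded orbits.

\begin{lemma}\label{lem:crofton}
\begin{enumerate}
\item[(a)] The function $m$ is constant along every strip.
\item[(b)] If $p(X)=p(Y)=0$, then the derivative of $m$ at $p$ in the vertical direction $p\circ\hat R(X,Y)$ is zero.
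\item[(c)] Suppose that at some point $\hat R(v,X)Y=\kappa(X,Y)v$ for a vector $v\ne0$ and all $X,Y$. Then the linear vector fields
\begin{equation}\label{eq:Z}
Z_{X,Y}(p)=p\circ\hat R(X,Y)-p(X)\kappa(Y,\cdot)+p(Y)\kappa(X,\cdot)
\end{equation}
on the cotangent space have bounded flows.
\end{enumerate}
\end{lemma}

\begin{proof}
As $\mu$ is parallel, the Fourier transform commutes with horizontal derivatives. The first equation in \eqref{eq:rap} becomes $p_j\nabla_im=p_i\nabla_jm$. So $\nabla_im=p_i\Psi$ for a function $\Psi$, which is (a). It follows that $[\nabla_i,\nabla_j]m=p_j\nabla_i\Psi-p_i\nabla_j\Psi$. This gives (b), because $p\circ\hat R(X,Y)=p\circ R(X,Y)$ for $X,Y\in\ker p$.

If $p(v)\ne0$, apply (b) to $X-\frac{p(X)}{p(v)}v$ and $Y-\frac{p(Y)}{p(v)}v$. The resulting direction is $Z_{X,Y}(p)$. Hence the flow of $Z_{X,Y}$ preserves $m$, and so it is bounded.
\end{proof}

We recall the criterion for Riemannian metrizability \cite{EM}, \cite[\S2]{Ma18}. A smooth field $\sigma$ of quadratic forms on $T^*M$ is constant along strips exactly when the trace-free part of $\nabla\sigma$ vanishes. We call such a field a \emph{quadratic integral}. On a connected manifold the quadratic integrals form a finite-dimensional space. If $\sigma$ is a positive definite one, then $g^{ij}=\det(\sigma)\,\sigma^{ij}$ defines a Riemannian metric with the geodesics of $\nabla$.

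\section{Concircular vector fields}\label{sec:conc}

A vector field $v$ is \emph{concircular} if $\nabla_Xv=\rho X$ for a function $\rho$. In that case $R(X,Y)v=(X\rho)Y-(Y\rho)X$. Taking a trace gives $d\rho=-P(\cdot,v)$, where $P=\operatorname{Ric}/(n-1)$. Thus concircular fields correspond to the parallel sections of the tractor connection \cite{BEG}
\begin{equation}\label{eq:tractor}
\mathcal D_X(v,\rho)=\bigl(\nabla_Xv-\rho X,\ X\rho+P(X,v)\bigr)\qquad\text{on }TM\oplus\R .
\end{equation}
Let $\tM$ be the universal cover. By the Hopf--Rinow theorem for $F$, any two points of $M$, or of $\tM$, lie on a geodesic.

\begin{proposition}\label{prop:V}
There is a $\pi_1(M)$-invariant space $\cV$ of bounded concircular fields on $\tM$, with $1\le\dim\cV\le n-1$, such that for $v\in\cV$ and all tangent vectors $\xi$
\begin{equation}\label{eq:V}
Q(v)=0,\qquad R(v,\xi)\xi\wedge v\wedge\xi=0 .
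\end{equation}
\end{proposition}

The group $\pi_1(M)$ preserves the supremum norm on $\cV$, so its image in $GL(\cV)$ is relatively compact. The proof of the proposition occupies the rest of this section.

\subsection{The contracted subspaces}

Put $a_k=\max\|A_{f_k}\|$ and $b_k=\max\|B_{f_k}\|$. All limits in $k$ are taken along one fixed nonprincipal ultrafilter. For each $x\in M$ we obtain a point $y=\lim f_k(x)$ and linear maps
\[
A=\lim A_{f_k}/a_k:T_xM\to T_yM,\qquad B=\lim B_{f_k}/b_k:T^*_xM\to T^*_yM
\]
of norm at most $1$. No continuity in $x$ is claimed. By Lemma~\ref{lem:bounded}(a), the quantities $|A\dot\gamma|$ and $|Bp|$ vary at most by a factor $C$ along a geodesic strip.

\emph{The map $B$ is nonzero at some point.} Choose unit covectors $p_k$ at points $x_k$ with $|B_{f_k}p_k|=b_k$. Let $p_0$, at $x_0$, be their limit, and let $z$ be the end of a short geodesic leaving $x_0$ in $\ker p_0$. After a change of size $o(1)$, the covector $p_k$ annihilates the short geodesic from $x_k$ to $z$. Transporting it to $z$ shows that $B\neq0$ at $z$. In the same way $A$ is nonzero at some point.

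\emph{We may assume that $B$ is nowhere invertible.} Suppose it is invertible at $x$, and that the corresponding limit for the sequence $f_k^{-1}$, normalized by $b_k'$, is invertible at $z$. A geodesic strip from $x$ to $f_k^{-1}(z)$ provides a covector at $z$ whose length $B_{f_k}^{-1}$ multiplies by at most $C/b_k$. So $b_kb_k'$ is bounded along the ultrafilter. Both factors are at least $1$, because the Jacobian of a diffeomorphism of $M$ takes the value $1$. Thus $B_{f_k}^{\pm1}$, and with them $df_k^{\pm1}$, are uniformly bounded for infinitely many $k$. This contradicts \eqref{eq:div}. Replacing $f_k$ by $f_k^{-1}$ if necessary, we get the claim.

Define $E_x\subset T_xM$ to be the image of $B^T$, that is, the annihilator of $\ker B$. Let $r=\max_x\dim E_x$. Then $1\le r\le n-1$. We record four properties.
\begin{enumerate}
\item[(E1)] Parallel transport along a geodesic preserves $E+\R\dot\gamma$.
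\item[(E2)] $R(v,\xi)\xi\in E+\R\xi$ for $v\in E$.
\item[(E3)] $A(E)=0$, and $(Bp)(A\xi)=0$ for all $p,\xi$.
\item[(E4)] $Q=0$ on $E_x$ for almost every $x$.
\end{enumerate}
The annihilator of $E+\R\xi$ is $\ker B\cap\xi^\perp$, so (E1) and (E2) follow from the two parts of Lemma~\ref{lem:bounded}. The products $A_fB_f^T$ and $B_f^TA_f$ are scalar, hence so are $AB^T$ and $B^TA$. As $B$ is singular, they vanish, which is (E3). Finally, $v=B^Tw$ is a limit of vectors $v_k=b_k^{-1}\varphi_{f_k}(df_k)^{-1}w_k$ with $w_k\to w$. Since $b_k\ge\varphi_{f_k}/\lambda_{f_k}$, we have $|df_k(v_k)|\le\lambda_{f_k}|w_k|$. So $Q(v)=\lim Q(df_k(v_k))=0$ wherever $\lambda_{f_k}\to0$.

Put
\[
\Omega=\{x:\dim E_x=r,\ A\ne0\text{ at }x\},\qquad \cO=\{\xi\in T_xM: x\in\Omega,\ A\xi\ne0\}.
\]
If $\dim E_x=r$, then by (E1) $\dim E=r$ along every geodesic that leaves $x$ outside $E_x$. These geodesics cover $M$ up to the null set $\exp_x(E_x)$. Similarly $A\ne0$ almost everywhere. So $\Omega$ has full measure. By (E1) and (E3), the set $\cO$ is disjoint from $E$ and invariant under the geodesic flow. Each fibre $\cO_z$ is the complement of a proper subspace. The sets $\exp_z(\cO_z)$ lie in $\Omega$, so $\Omega$ is open.

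For $\xi\in\cO_x$ define a positive definite form $S_\xi$ on $E_x^*$ by
\[
S_\xi(p|_E)=\theta_{A\xi}(Bp).
\]
By (E3) it is well defined and depends only on the line spanned by $\xi$ in $T_xM/E_x$. By \eqref{eq:AB} and Lemma~\ref{lem:bounded}(a),
\begin{equation}\label{eq:S}
S_{\dot\gamma}(p|_E)\text{ is constant along every geodesic strip with }\dot\gamma\in\cO .
\end{equation}

\emph{The distribution $E$ is smooth on $\Omega$.} Fix $x_0\in\Omega$. For small $\xi_j\in\cO_{x_0}$ put $z_j=\exp\xi_j$. For $x$ near $x_0$ let $\xi_j(x)$ be the initial vector of the short geodesic from $x$ to $z_j$.

If $r\le n-2$, take $\xi_1,\xi_2$ independent modulo $E_{x_0}$. The bundles $E_x+\R\xi_j(x)$ are smooth by (E1), and their intersection is $E_x$.

If $r=n-1$, the form $\sigma_x(p)=S_\xi(p|_E)$ does not depend on $\xi$. Take three pairwise independent $\xi_j$. By \eqref{eq:S} the restrictions of $\sigma_x$ to the three hyperplanes $\xi_j(x)^\perp$ depend smoothly on $x$, and they determine $\sigma_x$ linearly. So $\sigma$ is smooth, and so is the annihilator $E$ of its kernel.

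In particular (E4) holds on all of $\Omega$.

\subsection{The curvature along $E$}

We work locally in $\Omega$. By (E1), $\nabla_\xi v\in E+\R\xi$ for all $\xi$ and all sections $v$ of $E$. Hence $\nabla_\xi v\equiv-\Upsilon(v)\xi \pmod E$ for some $1$-form $\Upsilon$, and $E$ is parallel for the connections \eqref{eq:change}. In particular it is integrable.

Take coordinates $(x^a,y^i)$ in which $E$ is spanned by the $\partial_a$. Let $\Gamma^i_{jl}$ be the Christoffel symbols of $\nabla'$ with three $y$-indices. Modulo $E$ we have $R'(\partial_a,\partial_j)\partial_l\equiv\partial_a\Gamma^i_{jl}\,\partial_i$. By (E2), $\partial_a\Gamma^i_{jl}$ has the form $\delta^i_j\alpha_l+\delta^i_l\alpha_j$. Adding to $\Upsilon$ a form that vanishes on $E$, we arrange $\Gamma^i_{il}=0$. Then $\partial_a\Gamma^i_{jl}=0$. So $\nabla'$ projects to a connection on the local leaf space, and
\begin{equation}\label{eq:inE}
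R'(v,X)Y\in E\qquad\text{for }v\in E\text{ and all }X,Y.
\end{equation}

\begin{lemma}\label{lem:flat}
For $v\in E$ we have $\hat R(X,Y)v=0$ and $R'(v,X)Y=\kappa(X,Y)v$, where $\kappa$ is a bilinear form.
\end{lemma}

\begin{proof}
Throughout, $v,w\in E_x$.

\emph{Step 1: for $\xi\in\cO_x$, the transpose of $\hat R(\xi,v)|_E$ is skew for $S_\xi$.}
The geodesic $\gamma$ with initial vector $\xi$ projects to a geodesic of the leaf space. The preimage $\Sigma$ of the latter is a totally geodesic submanifold of dimension $r+1$. Fix a point $z_0\neq x$ on $\gamma$ close to $x$. The geodesics from $z_0$ to the points $z\in\Sigma$ near $x$ lie in $\Sigma$ and are tangent to $\cO$. Since $T_z\Sigma/E_z$ is a line, all vectors of $T_z\Sigma\setminus E_z$ belong to $\cO$ and give the same form $S_z$ on $E_z^*$. By \eqref{eq:S}, this form is $\hat\nabla$-parallel along all geodesics of $\Sigma$ transverse to $E$. The geodesics from $z_0$ show that it is smooth, so it is parallel on $\Sigma$. Its invariance under the curvature is the claim.

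\emph{Step 2: $R'(X,v)w=0$ and $R'(v,w)=0$.}
Let $\xi\in\cO_x$. By \eqref{eq:inE}, the trace $t$ of $R'(\xi,v)$ equals its trace on $E$. Step 1 gives $t-rt/(n+1)=0$. Thus $\hat R(X,v)=R'(X,v)$ for $X\in\cO_x$, and hence for all $X$.

By (E4) the operator $R'_v$ is scalar, so $R'(\xi,v)v\in\R\xi+\R v$. By \eqref{eq:inE} this vector lies in $\R v$, and by skewness it vanishes. Therefore $R'(X,v)w$ is skew in $v,w$ for all $X$. The Bianchi identity now gives
\begin{equation}\label{eq:bianchi}
R'(w,v)X=2R'(X,v)w .
\end{equation}
Let $T=R'(\xi,v)|_E$. The Jacobi operator $R'_{\xi+sv}$ acts on $E$ as $w\mapsto R'(w,\xi)\xi+3sTw$. It has real spectrum for every $s$, so $T$ has real spectrum. Being skew, $T$ is zero. This and \eqref{eq:bianchi} prove Step 2.

\emph{Step 3: the form $\kappa$.}
Let $m(p)\ne0$, $p|_E\ne0$ and $p(v)=0$. Put $Z=p\circ R'(X,v)$. By Step 2, $Z$ vanishes on $E$ and does not change if a vector of $E$ is added to $X$. By \eqref{eq:inE} it depends on $p$ only through $p|_E$. At each point of the line $p+\R Z$ we can add a vector of $E$ to $X$ so that Lemma~\ref{lem:crofton}(b) applies. Hence $m$ is constant on this line. Since $m$ decays at infinity, $Z=0$.

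So for fixed $X,Y$ the endomorphism $v\mapsto R'(v,X)Y$ of $E_x$ preserves the kernels of an open set of linear forms. It is therefore a scalar $\kappa(X,Y)$. By Step 2, $\kappa(X,w)=0$.

\emph{Step 4: flatness.}
By the Bianchi identity $R'(X,Y)$ is scalar on $E$. So $\hat R(X,Y)$ acts on $E$ as a scalar $s$. The field \eqref{eq:Z} satisfies $Z_{X,Y}(p)|_E=s\,p|_E$, and its flow is bounded by Lemma~\ref{lem:crofton}(c). Hence $s=0$.
\end{proof}

\subsection{Extension and boundedness}

By Lemma~\ref{lem:flat}, $E$ is locally spanned by $\hat\nabla$-parallel fields. They satisfy $\nabla_Xv=-\Upsilon(v)X$. The restriction $\Upsilon|_E$ does not depend on any choice. Thus the pairs $(v,-\Upsilon(v))$, $v\in E$, form a subbundle $\mathcal E$ of $TM\oplus\R$ over $\Omega$, which is parallel and flat for \eqref{eq:tractor}.

In any convex neighbourhood in $M$, pick $z\in\Omega$ and transport $\mathcal E_z$ along the geodesics from $z$. The resulting smooth subbundle agrees with $\mathcal E$ along the geodesics with initial vector in $\cO_z$, hence on a dense set. So $\mathcal E$ extends to a parallel flat subbundle over $M$. Its parallel sections over $\tM$ give an invariant $r$-dimensional space $\cV$ of concircular fields. The relations \eqref{eq:V} hold over $\Omega$ by (E4) and Lemma~\ref{lem:flat}, hence everywhere.

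It remains to bound $v\in\cV$. We lift $\Omega$, $\cO$ and $|Bp|$ to $\tM$ and fix $z\in\Omega$. Since $v(z)\in E_z$, we have $|p(v)|\le C_v|Bp|$ at $z$. The function $p(v)$ is constant along strips. So at the end $x$ of a geodesic $\gamma$ with initial vector in $\cO_z$,
\[
|p(v)|\le CC_v|Bp|\qquad\text{for }p\in\dot\gamma^\perp .
\]
Both sides depend only on $p|_{E_x}$, and $\dot\gamma\notin E_x$. Hence the inequality holds for all $p$, and $|v(x)|\le CC_v$. These points $x$ are dense in $\tM$. Proposition~\ref{prop:V} is proved. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We begin with three preparations. Let $0\ne v\in\cV$. Being bounded, $v$ is complete.

\emph{Normal form.} Let $N$ be a small disc of dimension $n-1$ transverse to $v$. The flow of $v$ immerses $\R\times N$ into $\tM$, and we pull everything back to this tube. Choose a function $\psi$ with $v(\psi)=-\rho$; it is unique up to a function on $N$. Take $\Upsilon=d\psi$ in \eqref{eq:change}. Then $\nabla'$ preserves the density $e^{(n+1)\psi}\mu$ and the vector field $e^{-\psi}v$. In coordinates $(x,y^i)$ with $\partial_x=e^{-\psi}v$ and $y\in N$,
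\begin{equation}\label{eq:normal}
\nabla'\partial_x=0,\qquad \nabla'_{\partial_j}\partial_l=q_{jl}(x,y)\,\partial_x+\Gamma^i_{jl}\,\partial_i .
\end{equation}
By \eqref{eq:V}, $\partial_x\Gamma^i_{jl}$ has the form $\delta^i_j\alpha_l+\delta^i_l\alpha_j$. Its trace vanishes because of the parallel density. So the $\Gamma^i_{jl}$ do not depend on $x$. They define a connection $\nabla^N$ on $N$ with a parallel density. Moreover $\hat R=R'$, and $R'(v,X)Y=\kappa(X,Y)v$ with $\kappa=\partial_xq$.

\emph{Projective flatness.} We use some classical facts about a connection with a parallel density. If all its Jacobi operators are scalar, then
\begin{equation}\label{eq:weyl0}
R(X,Y)Z=P(Y,Z)X-P(X,Z)Y .
\end{equation}
In dimension at least $3$ this implies that the connection is locally projectively flat. In dimension $2$ it always holds, and the obstruction to flatness is the projectively invariant Liouville tensor
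\[
\cL(X,Y,Z)=(\nabla_XP)(Y,Z)-(\nabla_YP)(X,Z).
\]
Differentiating $d\rho=-P(\cdot,v)$ shows that $\cL(\cdot,\cdot,v)=0$ for every concircular field.

\emph{Invariance of $v$.} Let $f$ be a lift to $\tM$ of a projective transformation. The field $\varphi_f^{-1}df(v)$ is concircular by \eqref{eq:change}. Two nonzero concircular fields that are pointwise proportional on an open set differ by a constant factor: this follows locally from $\nabla v=\rho\cdot\id$, and globally from \eqref{eq:tractor}. Hence
\begin{equation}\label{eq:inv}
df(v)=c_f\,\varphi_f\cdot v\circ f,\qquad c_f\in\R\setminus\{0\},
\end{equation}
provided that either $n=2$ and $\cL\not\equiv0$, or $n\ge3$ and the zero set of $Q$ is $\R v$ over some open set.

\subsection{Case 1: no nonzero field in $\cV$ has a zero}

Fix $0\ne v\in\cV$. Since $M$ is compact and $\pi_1(M)$ acts on $\cV$ through a relatively compact group, $c\le|v|\le C$ on $\tM$. An orbit of $v$ is a geodesic, along which $v=w\dot\gamma$ with $\dot w=\rho$. So $e^{-\psi}$ is proportional to $w$ there, and by Lemma~\ref{lem:bounded}(a) $\psi$ is bounded along each orbit. In particular $x$ ranges over $\R$.

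Introduce fibre coordinates $(\tau,u)$ by $e^\psi p=\tau\,dx+u_i\,dy^i$. Then $\tau=p(v)$, and $p$ is $\hat\nabla$-parallel exactly when $e^\psi p$ is $\nabla'$-parallel. Write $\partial^l=\partial/\partial u_l$. By \eqref{eq:normal}, constancy of $m$ along strips reads
\begin{equation}\label{eq:kinetic}
\tau\,\nabla^N_im-u_i\,\partial_xm+\tau^2q_{il}\,\partial^lm=0 .
\end{equation}
Let $m_s(x,y,u)$, $u\ne0$, be the Taylor coefficients of $m$ at $\tau=0$, and let $m_s=0$ for $s<0$. Then
\begin{equation}\label{eq:chain}
u_i\,\partial_xm_{s+1}=\nabla^N_im_s+q_{il}\,\partial^lm_{s-1}\qquad(s\ge-1).
\end{equation}
For $s=-1$ this says that $m_0$ does not depend on $x$. At every $y$ it is a nonzero function of $u$ that decays at infinity. So it is not constant along any family of parallel lines, and the functions $\partial^lm_0$ are linearly independent. Denote their span by $\mathcal T$.

In Steps 1--3, \emph{bounded} means bounded in $x\in\R$ for fixed $y$, locally uniformly in $u\ne0$.

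\medskip
\emph{Step 1: a Riemannian metric on $N$.}
Let $\omega^0$ be the shortest covector with $\omega^0(v)=1$, and write $e^\psi\omega^0=dx+\beta^0_idy^i$. The covectors $e^{-\psi}dy^i$ form geodesic strips along the orbits of $v$. By Lemma~\ref{lem:bounded}(a), the coframe $(\omega^0,e^{-\psi}dy^i)$ and its dual frame are bounded. Hence the function $(\tau,u)\mapsto m(x,y,\tau,u+\tau\beta^0)$ has bounded derivatives of all orders at $\tau=0$. In particular $m_1+\beta^0_l\partial^lm_0$ is bounded.

By \eqref{eq:chain} with $s=0$, $m_1$ is affine in $x$. It is bounded modulo $\mathcal T$, so $\partial_xm_1=b_l\partial^lm_0$ for a $1$-form $b$ on $N$. The same equation now says that $m_0$ is parallel for the linear connection $u\mapsto\nabla^N_Xu+u(X)b$ on $T^*N$. The curvature of this connection generates bounded flows, so it is trace-free. Its trace is $db$. We may therefore add to $\psi$ a function on $N$ with differential $-b$. In the new normal form
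\[
\nabla^Nm_0=0,\qquad \partial_xm_1=0 .
\]
It follows that $\beta^0$ is bounded, and then that all $m_s$ are bounded.

The set $K=\{u:|m_0(u)|\ge1\}\cup\{0\}$ is compact and has interior points. As in the Binet--Legendre construction \cite{MT}, put
\[
g(Y,Y)=\frac1{\operatorname{vol}K}\int_Ku(Y)^2\,du .
\]
This is a $\nabla^N$-parallel Riemannian metric on $N$. We write $\|u\|$ for the dual norm, and call $m_0$ \emph{radial} if $m_0=c_0\|u\|^{-n-1}$. As $m_0$ is parallel, it is radial either at all points of $\tM$ or at none.

Let $\beta$ be the $1$-form on $N$ for which $m_1+\beta_l\partial^lm_0$ is orthogonal to $\mathcal T$ in $L^2$ of the sphere $\|u\|=1$. Define a covector field $\omega$ by $e^\psi\omega=dx+\beta$. In the nonradial case put $U=0$. In the radial case define $U(x,y)$ by requiring that the coefficient of $\tau^2$ in $m(x,y,\tau,u+\tau\beta)$ have mean value $-\frac{n+1}2c_0U$ on that sphere.

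The norm $\|\cdot\|$ on $v^\perp$, the covector $\omega$ and the number $U$ are determined at each point by $v$ and $m$ alone. So they are globally defined on $\tM$. They are continuous functions of the image of $v$ in $TM$, which stays in a compact set of nonzero vectors. Hence $\|\cdot\|$ is uniformly comparable to $|\cdot|$, and $\omega$ and $U$ are uniformly bounded on $\tM$.

\medskip
\emph{Step 2: the coefficients $q_{il}$.}
Differentiate \eqref{eq:chain} for $s=1$ with respect to $x$:
\[
u_i\,\partial_x^2m_2=\kappa_{il}\,\partial^lm_0 .
\]
Suppose $\kappa\ne0$ at a point. If $\kappa$ were degenerate there, the right side would lie in a proper subspace for all $u$. Both sides would then vanish, contrary to the independence of the $\partial^lm_0$. So $\kappa$ is invertible, and the differential of $m_0$ is proportional to that of $\kappa^{-1}(u,u)$. Then $m_0$ is invariant under the identity component of the orthogonal group of $\kappa$, which is therefore bounded. Thus $\kappa$ is definite, $m_0$ is radial, and $\kappa$ is a multiple of $g$. (For $n=2$, $m_0$ is radial because it is even.)

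In the nonradial case, then, $m_2$ is affine in $x$. Being bounded, it is independent of $x$. In the radial case $\partial_x^2m_2$ is a multiple of $\|u\|^{-n-3}$, and the same reasoning applies to $m_2$ modulo such multiples. In both cases
\[
u_i\,\partial_xm_2=\tfrac12U_x\,g_{il}\,\partial^lm_0 .
\]
Insert this into \eqref{eq:chain} for $s=1$ and project orthogonally onto $\mathcal T$. The projection commutes with $\nabla^N$, and we get $q_{il}-\nabla^N_i\beta_l=\frac12U_xg_{il}$. So $\beta$ is closed. After adding a primitive of $\beta$ to $x$ we have
\begin{equation}\label{eq:q}
e^\psi\omega=dx,\qquad m_1\perp\mathcal T,\qquad q=\tfrac12U_x\,g .
\end{equation}

\subsubsection{Case 1a: $n\ge3$}

\emph{Step 3: $U$ does not depend on $y$.} Only the radial case needs an argument. By Step 2, $m_2+\frac{n+1}2c_0U\|u\|^{-n-3}$ is independent of $x$. Equation \eqref{eq:chain} for $s=2$ is
\begin{equation}\label{eq:s2}
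u_i\,\partial_xm_3=\nabla^N_im_2+\tfrac12U_x\,g_{il}\,\partial^lm_1 .
\end{equation}
Take the component of this covector identity orthogonal to $u$, and integrate over $\|u\|=1$. The left side drops out. So does the last term, because the integral of the spherical gradient of $m_1$ is $(n-2)\int m_1u=0$. We find that a nonzero multiple of $d_yU$ is independent of $x$; the multiple is nonzero because $n\ge3$.

Therefore $\nabla^Nm_2$ is independent of $x$. Now average \eqref{eq:s2} over $x\in[-T,T]$ and let $T\to\infty$. Since $m_3$ and $U$ are bounded, we obtain $\nabla^Nm_2=0$. Its mean value on the sphere gives $d_yU=0$.

\medskip
\emph{Step 4: the Riemannian metric.} For a constant $C_1$ put
\[
\sigma(p)=\|p-p(v)\omega\|^2+(U+C_1)\,p(v)^2 .
\]
In our coordinates $\sigma=\|u\|^2+(U+C_1)\tau^2$. By \eqref{eq:q} and Step 3 it satisfies \eqref{eq:kinetic}. So $\sigma$ is a quadratic integral on $\tM$. It is uniformly bounded, and for large $C_1$ it is uniformly positive definite.

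The bounded quadratic integrals on $\tM$ form a finite-dimensional space, on which $\pi_1(M)$ preserves the supremum norm. Average $\sigma$ over the compact closure of the image of $\pi_1(M)$. The result is a positive definite quadratic integral on $M$. Hence $F$ is projectively equivalent to a Riemannian metric.

\subsubsection{Case 1b: $n=2$}

Here $\cV=\R v$, so deck transformations preserve $v$ up to sign. Let $\varepsilon$ be a covector field in $v^\perp$ with $\|\varepsilon\|=1$. Take $y$ to be arc length for $g$, so that $dx=e^\psi\omega$ and $dy=e^\psi\varepsilon$. The densities $|dx\wedge dy|$ and $e^{3\psi}\mu$ are both parallel. After adding a constant to $\psi$ we thus have $e^\psi\mu=|\omega\wedge\varepsilon|$.

This makes $\psi$ a function on $M$, and $dx^2+dy^2$ a flat metric on $M$. So $(x,y)$ identifies $\tM$ with $\R^2$. By Bieberbach's theorem the translations in $\pi_1(M)$ form a lattice, which is a characteristic subgroup. The Ricci tensor of $\nabla'$ is $\kappa\,dy^2$ with $\kappa=\frac12U_{xx}$, and $\cL(\partial_x,\partial_y,\partial_y)=\kappa_x$.

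If $\kappa_x\equiv0$, the bounded function $U$ is a polynomial in $x$, so $q=0$. Then $\nabla'$ is the Levi-Civita connection of $dx^2+dy^2$, and we are done.

Otherwise \eqref{eq:inv} holds. A lift $f=(f^1,f^2)$ of a projective transformation then satisfies
\[
f^2=f^2(y),\qquad f^1_x=c_f\,|f^1_x\,f^2_y|^{1/3}.
\]
So $f^1_x$ depends only on $y$. Since $f$ normalizes the lattice, it differs by a periodic map from a linear map of determinant $\pm1$. Hence $f^1_x$ is constant, so is $f^2_y$, and $|f^1_xf^2_y|=1$. Thus $f$ preserves the parallel density of $\nabla'$, hence $\nabla'$ itself, and hence $\kappa\,dy^2$.

As $\kappa$ is bounded and not identically zero, $|f^2_y|=|f^1_x|=1$ and $\kappa\circ f=\kappa$. Differentiating the last equation gives $|\kappa_x|\,|f^1_y|\le2\max|\kappa_y|$. So at each point of the open set $\{\kappa_x\ne0\}$ the maps $df^{-1}$ are bounded independently of $f$. This contradicts \eqref{eq:div}.

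\subsection{Case 2: some nonzero $v\in\cV$ vanishes at a point $z$}

By \eqref{eq:tractor}, $\rho\ne0$ at each zero of $v$. So the zeros are nondegenerate sources and sinks, and we may assume that $z$ is a source. Along a geodesic from $z$, \eqref{eq:tractor} gives $v=w\dot\gamma$ with $\dot w=\rho$. Up to the first positive zero of $w$, such a geodesic is an orbit of $v$.

\subsubsection{The universal cover is compact}

Suppose $w$ has no positive zero on any geodesic from $z$. Then $\tM$ is the unstable manifold of $z$. It is diffeomorphic to $\R^n$, and $z$ is the only zero of $v$. So $\pi_1(M)$ is infinite, and there are deck transformations $\delta_j\ne\id$ with $(\delta_j)_*v\to v$ in $\cV$. Nondegenerate zeros persist, so $\delta_j(z)\to z$. This is impossible.

Hence some orbit from $z$ ends at a sink $z'$. In the sphere $S$ of directions at $z$, the directions of the orbits ending at $z'$ form an open set. By the first variation formula, the $F$-length $\ell$ of these orbits is constant on each component of that set. A geodesic in a limit direction therefore also reaches $z'$. Its first positive zero is a sink, which attracts the neighbouring orbits and so is $z'$. The component is thus all of $S$.

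Let $W$ be the union of these orbits. It is open, and $W\cup\{z,z'\}$ is compact. By connectedness $W=\tM\setminus\{z,z'\}$. So $\tM$ is compact, and $v$ has exactly two zeros.

We use polar coordinates $(y,t)\in S\times(0,\ell)$ on $W$, with $t$ the $F$-arc length. They identify $T_{(y,t)}\tM/\R v$ with $T_yS$. A vector $\eta\in T_yS$ determines a variation field $\eta(t)$ along the orbit, which is smooth on $[0,\ell]$ and vanishes at both ends.

\subsubsection{The connection is projectively flat}

Suppose it is not. We claim that \eqref{eq:inv} holds, and that there are quadratic forms $\kappa_0(y,t)$ on $T_yS$ with the following properties.
\begin{enumerate}
\item[(K1)] $\kappa_0$ is smooth on $W$, continuous on $S\times[0,\ell]$, zero for $t=0$, and not identically zero.
\item[(K2)] At each point of $W$, $\kappa_0$ is zero or definite.
\item[(K3)] $\kappa_0$ is invariant under the projective transformations of $\tM$ that fix $z$ and satisfy \eqref{eq:inv}.
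\end{enumerate}

For $n=2$ put $\kappa_0(\eta,\eta)=\int_0^t\cL(\partial_t,\eta,\eta)\,dt$. As $\cL(\cdot,\cdot,v)=0$, the integrand depends only on $\eta$ modulo $v$, and it determines $\cL$. The claims follow.

Let $n\ge3$, and use the normal form \eqref{eq:normal}. For $\xi\notin\R v$ projecting to $\eta$, the operator $R'_\xi$ has the eigenvector $v$ with eigenvalue $\kappa(\eta,\eta)$. It induces $R^N_\eta$ on the quotient. So $R^N_\eta$ is diagonalizable, and the squared differences of its eigenvalues are at most $2Q(\xi)$. They do not depend on $t$, whereas $Q(\eta(t))\to0$ as $t\to0$. Hence all $R^N_\eta$ are scalar, and $R^N$ has the form \eqref{eq:weyl0} with a symmetric tensor $P^N$.

Put $\kappa_0=\kappa-P^N$. Then $\kappa_0(\eta,\eta)$ is the difference between the eigenvalue of $R_\xi$ on $v$ and its remaining eigenvalue, and
\[
Q(\xi)=\tfrac{n-2}{n-1}\,\kappa_0(\eta,\eta)^2 .
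\]
This gives (K1) and (K3). On $v^\perp$ the field \eqref{eq:Z} equals
\[
p\mapsto p(Y)\kappa_0(X,\cdot)-p(X)\kappa_0(Y,\cdot).
\]
If $\kappa_0$ were nonzero and degenerate, we could take $X\ne0$ in its kernel and $Y$ outside it. The field would then be nonzero and nilpotent, contrary to Lemma~\ref{lem:crofton}(c). If $\kappa_0$ were indefinite, we could take null vectors $X,Y$ with $\kappa_0(X,Y)=1$. Then $\kappa_0(X,\cdot)$ would be an eigenvector with eigenvalue $1$, again contrary to that lemma. So (K2) holds. Where $\kappa_0\ne0$ the zero set of $Q$ is $\R v$, which gives \eqref{eq:inv}. The claim is proved.

\medskip
Lift the maps $f_k$ to $\tM$. By \eqref{eq:inv} they permute $z$ and $z'$. Passing to a subsequence and composing with a fixed transformation, we may assume that they fix $z$. Then
\[
f_k(y,t)=\bigl(\chi_k(y),T_k(y,t)\bigr),
\]
where $\chi_k$ is induced by $L_k=df_k(z)$ and $T_k$ is increasing in $t$.

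By (K1) there are a small box in $W$ and a local vector field $\eta(y)$ such that $\zeta=\kappa_0(\eta,\eta)$ and $\partial_t\zeta$ have no zeros on the closure of the box. There $\kappa_0$ is definite. Since $\kappa_0$ is bounded and invariant, the Jacobians of $\chi_k$ are bounded below on a fixed open subset of $S$. At a unit vector $\xi$ this Jacobian is $|\det L_k|/|L_k\xi|^n$, and the open subset contains vectors with $|L_k\xi|\ge c\|L_k\|$. So $|\det L_k|\ge c\|L_k\|^n$, and we may assume that $\chi_k$ converges smoothly to a diffeomorphism.

Put $\zeta_k(y,s)=\kappa_0(\chi_k(y),s)(d\chi_k\eta,d\chi_k\eta)$. These functions are equicontinuous for $s\in[0,\ell]$. They have uniformly bounded derivatives for $s$ in compact subsets of $(0,\ell)$. By (K3),
\begin{equation}\label{eq:zeta}
\zeta(y,t)=\zeta_k\bigl(y,T_k(y,t)\bigr).
\end{equation}
On a smaller box, and for a small fixed $\delta$, the differences $\zeta(y,t\pm\delta)-\zeta(y,t)$ are bounded away from zero. Monotonicity of $T_k$ and equicontinuity of $\zeta_k$ show that $T_k$ stays in a compact subset of $(0,\ell)$ there.

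By \eqref{eq:zeta}, the functions $y\circ f_k^{-1}$ and $\zeta\circ f_k^{-1}$ now have uniformly bounded differentials on the image of the smaller box. But $(y,\zeta)$ are coordinates on the box. So $\lambda_{f_k}$ is bounded below on it, contrary to \eqref{eq:div}. Thus $\nabla$ is projectively flat.

\medskip
As $\tM$ is compact, the developing map $\tM\to S^n$ is a covering, hence a projective diffeomorphism. The finite group $\pi_1(M)$ acts on $S^n$ by linear maps of determinant $\pm1$, so it preserves a scalar product on $\R^{n+1}$. The corresponding round metric descends to $M$ and is projectively equivalent to $F$. Theorem~\ref{thm:main} is proved. \qed

\section{Proofs of the remaining statements}

\begin{proof}[Proof of Theorem~\ref{thm:class} and Corollary~\ref{cor}]
If $\Proj(M,F)$ is compact, average $f^*F$ with respect to its Haar measure. The Euler--Lagrange equation is linear in the Lagrangian, so the average is a projectively equivalent Finsler metric. This is case 1.

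Otherwise $F$ is projectively equivalent to a Riemannian metric $g$, by Theorem~\ref{thm:main}. Zeghib \cite{Ze16} proved the following. If a closed Riemannian manifold $(M,g)$ is not a finite quotient of a round sphere and $\Proj(M,g)\ne\Aff(M,g)$, then $\Aff(M,g)=\Iso(M,g)$, and this group has finite index in $\Proj(M,g)$. Our group is noncompact, so either case 2 holds or $\Proj(M,F)=\Aff(M,g)$.

In the latter case consider the de Rham decomposition of $\tM$. A subgroup of finite index in $\Aff(M,g)$ preserves each factor, and it acts isometrically on the non-Euclidean factors \cite[Ch.~VI, \S3]{KN}. It also preserves volume. If the Euclidean factor had dimension at most $1$, this subgroup would consist of isometries, and $\Aff(M,g)$ would be compact. So case 3 holds.

For the corollary, note that $\pi_1(M)$ is infinite in case 3. Also, by Yano's theorem \cite[Ch.~VI, \S3]{KN}, the identity component of the affine group of a closed Riemannian manifold consists of isometries.
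\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:complete}]
Let $\mathcal C\subset\R^n$ be the product of an open $(n-1)$-dimensional ball and a line. Exhaust it by compact convex sets $K_j\subset\operatorname{int}K_{j+1}$. Let $\nu_j\ge0$ be a smooth function on the space of hyperplanes that is positive exactly on those missing $K_j$. The Crofton integral
\[
F_j(x,\xi)=\int_{S^{n-1}}|p\cdot\xi|\;\nu_j(p,p\cdot x)\,dp
\]
is convex in $\xi$ and smooth for $\xi\neq0$, and straight lines are its extremals \cite{Po,AF}. It vanishes over $K_j$ and is positive elsewhere. Scale $\nu_j$ so that every path from $K_j$ to $\partial K_{j+1}$ has $F_j$-length at least $1$. The locally finite sum $F=|\xi|+\sum_jF_j$ is then a complete reversible Finsler metric on $\mathcal C\cong\R^n$ with straight geodesics.

In homogeneous coordinates $(w,s)\in\R^{1,n-1}\oplus\R$, the domain $\mathcal C$ is the set where $w$ is timelike. It is preserved by the connected group $H$ of maps
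\[
(w,s)\mapsto(\Lambda w,\ as+\alpha(w)),\qquad\Lambda\in SO_0(1,n-1),\quad a>0,\quad\alpha\text{ linear}.
\]
Suppose $H$ is affine for a Finsler metric with straight geodesics. Its Berwald curvature $\partial^3_\xi G$ is then an invariant tensor, homogeneous of degree $-1$. As $a\to0$, the maps $(w,s)\mapsto(w,as)$ keep each point in a compact set, and their smallest singular values tend to zero. The proof of Lemma~\ref{lem:douglas} shows that $\partial^3_\xi G=0$.

By Szab\'o's theorem \cite{Sz}, the geodesics are then those of the Levi-Civita connection of a Riemannian metric, with the same parametrization. By Beltrami's theorem that metric has constant curvature. If the curvature were nonzero, $H$ would preserve the Ricci tensor and so act by isometries. This is impossible, since the above maps have fixed points with eigenvalue $a$. So the connection is flat. It is then the standard connection on the complement of a projective hyperplane, and this hyperplane must be $H$-invariant. For $n\ge3$ the only hyperplane invariant under $SO_0(1,n-1)$ is $\{s=0\}$, and $H$ does not preserve it.
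\end{proof}

\section{Conclusion}

On closed manifolds, every noncompact projective group of a Finsler metric already occurs in Riemannian geometry. This is the projective counterpart of the conformal theorem in \cite{MRTZ}. There the Riemannian metric exists for every Finsler metric and is built point by point. Here it is produced by the divergent sequence, and the compactness of the manifold is used to turn polynomial growth along the contracted directions into constancy.

Two questions remain open. We used the positivity of $h_\xi$, whereas \cite{MRTZ} allows arbitrary smooth convex norms, and we do not know whether Theorem~\ref{thm:main} holds in that generality. Also, the metrics in Proposition~\ref{prop:complete} are projectively flat, and we have not classified the complete Finsler manifolds whose projective group is affine for no projectively equivalent metric.

\end{document}
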